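\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\divG}{\operatorname{div}_\Gamma}

\title{Local convergence of Fekete points on smooth surfaces\\ and Korevaar's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fekete points on a smooth closed hypersurface in $\R^{n+1}$, $n\ge2$, are studied as an
approximation of Symm's integral equation by $N$ equal point charges. We prove a local error
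estimate that holds down to the spacing $h=N^{-1/n}$ of the points, identifies the leading
error term, and gains a power in the remainder. It implies that the discrepancy on sets with
regular boundary is $O(N^{-1/n})$. This was conjectured by Korevaar and was known up to a
logarithmic factor. We also obtain a two-term expansion of the minimal energy with a power
saving in the remainder.
\end{abstract}

\section{Introduction}

Fekete points are the positions of least energy of $N$ equal charges on a conductor. On a closed
surface $\Gamma\subset\R^{n+1}$, $n\ge2$, they minimize $\sum_{i\ne j}|x_i-x_j|^{1-n}$; for the
sphere $S^2$ this is Thomson's problem. Their normalized counting measure $\mu_N$ converges to
the equilibrium measure $\mu$, whose density solves Symm's integral equation with a constant
right-hand side. Fekete points are thus a discretization of this equation with mesh size
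$h=N^{-1/n}$, and it is natural to ask how large the error is on a given part of the surface.

Quantitative answers go back at least to Sj\"ogren \cite{Sj}. Dahlberg \cite{Da} showed that the
points are separated by a multiple of $h$, and Korevaar and Monterie \cite{KM} proved that the
potential of $\mu_N-\mu$ is $O(h)$ at a fixed distance from $\Gamma$. Korevaar \cite{Ko}
conjectured that
\begin{equation}\label{eq:korevaar}
|\mu_N(E)-\mu(E)|\le C N^{-1/n}
\end{equation}
for sets $E\subset\Gamma$ with regular boundary, in particular uniformly for all caps on a
sphere. G\"otz \cite{Go} proved \eqref{eq:korevaar} with an additional factor $\log N$. To our
knowledge this is the best bound available, even on $S^2$; see \cite{BG} and \cite{MM}, where
other Riesz energies are treated as well.

More is known about the local structure of Coulomb and Riesz systems confined by a potential in
Euclidean space. The second term of the minimal energy was found in \cite{PS}. Equidistribution
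of energy and charge is studied in \cite{RNS,PRN}, and local laws and bounds for linear
statistics of Riesz gases are given in \cite{PeS}. The kernel $|x|^{1-n}$ on an $n$-dimensional
surface is a borderline case for \eqref{eq:korevaar}: the natural bound for smooth test functions
contributes the same amount to the discrepancy at every dyadic scale between $h$ and $1$.

In this article we improve that bound by a power of the ratio of scales, after subtracting a
smooth term of order $h$. This proves Korevaar's conjecture on every smooth closed connected
hypersurface. It also gives a local version of \eqref{eq:korevaar} on all scales above $h$, and
it shows that the rate is exact when the equilibrium density is not constant. All results hold
for weighted Fekete points, that is, for Symm's equation with any smooth positive solution.

Our viewpoint is suggested by, and our proof has parallels with, the local error analysis of the boundary element method by
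Faustmann and Melenk \cite{FM}. There, one passes from the discrete density to its potential in
the volume, splits into a near and a far field, exploits interior regularity and the tamed
singularity of commutators, and concludes by duality with a shift theorem. Galerkin orthogonality
is not available for point charges. We replace it by two consequences of minimality: the energy
is stationary under tangential flows, and it cannot be lowered by exchanging a piece of the
configuration for a sheared copy of a piece. Cut-and-paste arguments for the distribution of
energy appear in \cite{ACO,RNS}. The idea of controlling the first variation of the energy by
comparing a transport with an independent energy expansion is due to Lebl\'e and Serfaty
\cite{LS}, see also \cite{Se}. Our proofs use none of the theorems of these papers, and they need
no screening construction.

Section~\ref{sec:main} states the results, and Section~\ref{sec:proofs} contains their proofs.
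It begins with bounds for the potential and for the far field. Next we determine the local
energy and the local stress of the configuration, and then derive the error estimate.
Section~\ref{sec:examples} discusses the sphere and the sharpness of the rate.

\subsection{Notation}
Let $G(x)=|x|^{1-n}$ on $\R^{n+1}$, so that $-\Delta G=c_n\delta_0$ with $c_n>0$. For a compactly
supported signed measure $\theta$ we write
\[
\theta(\phi)=\int\phi\,d\theta,\qquad V\theta=G*\theta,\qquad
I(k,\theta)=\iint_{x\ne y}k(x-y)\,d\theta(x)\,d\theta(y).
\]
A function $v$ on $\Gamma$ is identified with the measure $v\,dS$. A \emph{kernel} is an even
function $H\in C^\infty(\R^{n+1}\setminus\{0\})$ that is homogeneous of degree $1-n$. We fix a
smooth, radially nonincreasing function $\chi$ with $\chi=1$ on $B(0,1)$ and support in $B(0,2)$,
and set $\chi_t=\chi(\cdot/t)$.

A \emph{bump of scale $t$ and order $k$} is a function $\phi\in C^k(\R^{n+1})$ that is supported
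in a ball of radius $t$ and satisfies $|\nabla^j\phi|\le t^{-j}$ for $0\le j\le k$. The order is
$2$ unless stated otherwise. A function on $\Gamma$ or on a hyperplane that has these properties
up to constants is the restriction of a bounded multiple of a bump of comparable scale: extend it
constantly in the normal direction and cut off. We use this without further comment.

The constants in $\lesssim$ and $O(\cdot)$, and those denoted by $C$ and $c$, depend only on
$\Gamma$, on the density $\rho$ below, and on finitely many derivatives of the kernels involved
on the unit sphere. They never depend on $N$ or on the choice of a minimizer.

\section{Main Results}\label{sec:main}

\begin{assumption}\label{ass}
$\Gamma\subset\R^{n+1}$, $n\ge2$, is a compact connected $C^\infty$ hypersurface without
boundary. The function $\rho\in C^\infty(\Gamma)$ is positive with $\int_\Gamma\rho\,dS=1$, and
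$f:=V\rho$ on $\Gamma$.
\end{assumption}

We use three classical facts. The operator $V$ is bijective on $C^\infty(\Gamma)$, and its inverse
is a pseudodifferential operator of order $1$ \cite[Ch.~7, \S11]{Ta}. The potential of a smooth
density is Lipschitz continuous on $\R^{n+1}$. The equilibrium measure $\mu_0$, which is the
probability measure on $\Gamma$ whose potential is constant on $\Gamma$, has a smooth positive
density.

Let $X=\{x_1,\dots,x_N\}\subset\Gamma$ be any minimizer of
\[
E_N(X):=\sum_{i\ne j}G(x_i-x_j)-2N\sum_i f(x_i),
\]
and put
\[
\mu_N:=\frac1N\sum_i\delta_{x_i},\qquad \mu:=\rho\,dS,\qquad h:=N^{-1/n}.
\]
For $\mu=\mu_0$ the function $f$ is constant, and $X$ is a set of classical Fekete points.

\subsection{The distribution of the points}
The leading error term involves a constant $\xi_n<0$ that depends only on $n$ and is constructed
in Proposition~\ref{prop:local}. Set $\beta:=(1-\frac1{2n})\xi_n$, and let
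$\rho_1\in C^\infty(\Gamma)$ and $\kappa\in\R$ be the unique solution of
\begin{equation}\label{eq:rho1}
V\rho_1=\kappa-\beta\rho^{1-1/n}\quad\text{on }\Gamma,\qquad\int_\Gamma\rho_1\,dS=0 .
\end{equation}
Our main theorem bounds the local error that remains after this correction.

\begin{theorem}\label{th:local}
Let Assumption~\ref{ass} hold and let $h\le r\le1$. Then every bump $\phi$ of scale $r$ and order
$4$ satisfies
\[
\Big|\int\phi\,d\mu_N-\int_\Gamma\phi\,(\rho+h\rho_1)\,dS\Big|
\le C\,h\,r^{n-1}\Big(\frac hr\Big)^{1/30}.
\]
\end{theorem}

The last factor is summable over dyadic scales. This yields the following bound for sets, in
which $\partial E$ denotes the boundary relative to $\Gamma$.

\begin{corollary}[Korevaar's conjecture]\label{cor:korevaar}
Let Assumption~\ref{ass} hold. Let $E\subset\Gamma$ be a Borel set contained in a ball of radius
$r$, where $h\le r\le\diam\Gamma$. Assume that, for every $t\in[h,r]$, the set $\partial E$ can
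be covered by at most $K(r/t)^{n-1}$ balls of radius $t$. Then
\[
\big|\#(X\cap E)-N\mu(E)\big|\le C(1+K)\Big(\frac rh\Big)^{n-1}.
\]
In particular, $|\mu_N(E)-\mu(E)|\le C(1+K)N^{-1/n}$.
\end{corollary}

\begin{remark}
Without the factor $(h/r)^{1/30}$, Theorem~\ref{th:local} follows from the boundedness of the
potential (Lemma~\ref{lem:interior}), and summation over scales then produces the logarithm of
\cite{Go}. For $r=1$, Theorem~\ref{th:local} identifies the leading term in the $O(h)$ bound of
\cite{KM} on smooth surfaces. We have not tried to optimize the exponent $1/30$.
\end{remark}

\subsection{The minimal energy}
The same constant $\xi_n$ determines the second term of the energy.

\begin{theorem}\label{th:energy}
Under Assumption~\ref{ass},
\[
E_N(X)=-N^2\int_\Gamma f\rho\,dS+\xi_nN^{2-1/n}\int_\Gamma\rho^{2-1/n}\,dS
+O\big(N^{2-1/n-1/(14n)}\big).
\]
\end{theorem}

\begin{remark}
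An expansion of this form in Euclidean space, without a rate, is proved in \cite{PS}. On the
sphere, the existence of the second coefficient is part of the conjectures in \cite{KS,BHS}.
These also predict its value for $n=2$, about which we make no claim.
\end{remark}

\section{Proof of main results}\label{sec:proofs}
The statements are trivial for bounded $N$, so we assume that $R:=1/h$ is large. Until the proof
of Theorem~\ref{th:local} we work in dilated variables: we write $\Gamma$, $X$, $\rho$ for
$R\Gamma$, $RX$, $\rho(\cdot/R)$. Then $\int_\Gamma\rho\,dS=N$ and $1\lesssim\rho\lesssim1$. The
curvature of $\Gamma$ and the gradient of $\rho$ are $O(1/R)$, and $V\rho$ has Lipschitz constant
$O(1)$ on $\R^{n+1}$. For finite sets $Y\subset\Gamma$ put
\[
\nu_Y:=\sum_{y\in Y}\delta_y-\rho\,dS,\qquad U_Y:=V\nu_Y,\qquad \F(Y):=I(G,\nu_Y),
\]
and abbreviate $\nu:=\nu_X$, $U:=U_X$. On sets of $N$ points, $\F$ equals
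$R^{1-n}\big(E_N+N^2\int f\rho\,dS\big)$, where the bracket is evaluated in the original
variables. Hence $X$ minimizes $\F$ among these sets.

\subsection{Technical preliminaries}
Part (ii) of the first lemma is essentially known \cite{Da,KM,Go}. We include its short proof.

\begin{lemma}\label{lem:potential}
\begin{enumerate}[(i)]
\item $\F(X)\le\F(Y)+C|\#Y-N|$ for every finite set $Y\subset\Gamma$.
\item The points of $X$ have mutual distances at least $c$, and
$|U(x)|\lesssim1+\dist(x,X)^{1-n}$ for all $x\in\R^{n+1}\setminus X$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Proof of (i):} Adding a point $x$ to $Y$ changes $\F$ by $2U_Y(x)$. Let $\mu_0$ be the
equilibrium measure of the dilated surface and $\gamma_0>0$ its potential on $\Gamma$. Then
\begin{equation}\label{eq:mean}
\int U_Y\,d\mu_0=\gamma_0(\#Y-N).
\end{equation}
So if $\#Y<N$, we can add a point and decrease $\F$.

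Now let $Y$ minimize $\F$ among sets of $k\ge N$ points. Replace each $\delta_y$ by the uniform
probability measure on the unit sphere about $y$. This does not increase the interaction of
distinct points, creates the self-energy $1$ for each point, and changes the interaction of each
point with $\rho$ by $O(1)$. The resulting measure has nonnegative energy, so $\F(Y)\ge-Ck$.
Put $U_y:=U_Y-G(\cdot-y)$ and $a:=\max_{y\in Y}U_y(y)$. Minimality gives
$U_y(y)=\min_\Gamma U_y$, and therefore $U_Y\ge a$ on $\Gamma$. There is $c\in(0,1]$ with
$\rho\,dS\ge cN\mu_0$. By \eqref{eq:mean},
\[
\int U_Y\rho\,dS\ge Na+cN\int(U_Y-a)\,d\mu_0\ge(1-c)Na .
\]
It follows that
\[
ka\ge\sum_{y\in Y}U_y(y)=\F(Y)+\int U_Y\rho\,dS\ge-Ck+(1-c)Na .
\]
Since $k-(1-c)N\ge ck$, we obtain $a\ge-C$. Removing a point at which $a$ is attained changes
$\F$ by $-2a\le C$. Induction on $|\#Y-N|$ proves (i).

\emph{Proof of (ii):} For $Y=X$ we have just seen that $U\ge-C$ on $\Gamma$. By the minimum
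principle this holds on $\R^{n+1}$. For $x\in X$, \eqref{eq:mean} gives
$U_x(x)=\min_\Gamma U_x\le0$. Let $x'\in X\setminus\{x\}$, and average $U$ over the unit sphere
about $x$. The charges at $x$ and $x'$ contribute at most $1$ each, the potential of the other
charges is superharmonic, and $V\rho$ is Lipschitz. Thus $-C\le C+U_x(x)-G(x-x')$, which gives
$|x-x'|\ge c$.

The function $U_x+V\rho-V\rho(x)$ is harmonic in $B(x,c)$ and nonpositive at $x$. It is bounded
below by $-C$ on $\partial B(x,c/2)$, and hence in $B(x,c/2)$. Harnack's inequality yields
$U_x\le C$ in $B(x,c/4)$. Outside the union of these balls, $U$ is subharmonic and tends to zero
at infinity, so $U\le C$ there.
\end{proof}

We call a signed measure $\theta$ \emph{$b$-balanced} if $|\theta(\phi)|\le b\,t^{n-1}$ for every
$t\ge1$ and every bump $\phi$ of scale $t$. The next lemma is our interior regularity estimate.

\begin{lemma}\label{lem:interior}
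The measure $\nu$ is $C$-balanced. For $\ell\ge1$, the far field
$U^\ell:=\big(G(1-\chi_\ell)\big)*\nu$ satisfies $|\nabla^jU^\ell|\lesssim\ell^{-j}$ for $j\le2$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:potential} gives $\int_{B(x,t)}|U|\lesssim t^{n+1}$ for $t\ge1$. The first claim
follows from $c_n\nu(\phi)=-\int U\Delta\phi$. The function $k:=\Delta\big(G(1-\chi_\ell)\big)$
is supported in $B(0,2\ell)$ and satisfies $|\nabla^jk|\lesssim\ell^{-n-1-j}$. Since
$c_nU^\ell=-k*U$, the second claim follows as well.
\end{proof}

Balanced measures have little energy at long range.

\begin{lemma}\label{lem:far}
Let $1\le\ell\lesssim L$. Let $\theta$ be $b$-balanced and supported in a subset of $\Gamma$, or
of a hyperplane, of diameter $O(L)$.
\begin{enumerate}[(i)]
\item If $|\nabla^ju|\le\ell^{-j}$ for $j\le2$, then $|\theta(u)|\lesssim bL^n/\ell$.
\item For every kernel $H$ we have $|I(H(1-\chi_\ell),\theta)|\lesssim b^2L^n/\ell$.
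\end{enumerate}
\end{lemma}

\begin{proof}
For (i), a partition of unity writes $u$ on the support of $\theta$ as a sum of $O((L/\ell)^n)$
bounded multiples of bumps of scale $\ell$. For (ii), write $H(1-\chi_\ell)=\sum_tH_t$ with
$H_t:=H(\chi_{2t}-\chi_t)$ and $t=\ell,2\ell,4\ell,\dots$. Only the terms with $t\lesssim L$
contribute. For $j\le2$, the components of $t^{n-1+j}\nabla^jH_t$ are bounded multiples of bumps
of scale $4t$. Hence $|\nabla^j(H_t*\theta)|\lesssim b\,t^{-j}$, and (i) gives
$|I(H_t,\theta)|\lesssim b^2L^n/t$. Now sum over $t$.
\end{proof}

For the near field a crude bound is enough. Let $\theta$ be carried by $\Gamma$ or by a
hyperplane, and let it consist of a bounded density and of unit masses with mutual distances
$\gtrsim1$. Summation over dyadic shells gives, for every unit ball $B$ and every $\ell\ge1$,
\begin{equation}\label{eq:near}
\int_B\int_{0<|x-y|<4\ell}|x-y|^{j-n}\,d|\theta|(y)\,d|\theta|(x)\lesssim\ell^j,\qquad j=1,2.
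\end{equation}
For a kernel $H$ we define a signed measure on $\Gamma$ by
\[
m_{H,\ell}(A):=\int_A\int_{y\ne x}(H\chi_\ell)(x-y)\,d\nu(y)\,d\nu(x).
\]
By \eqref{eq:near}, its total variation on any unit ball is $O(\ell)$.

\subsection{Local energy and stress (proof of Theorem~\ref{th:energy})}
We compare pieces of configurations after flattening them. Let $L\ge2$ and $M\ge1$. An
\emph{ellipsoid of size $L$} is a solid $n$-dimensional ellipsoid $Q$ in a hyperplane with
semi-axes in $[L/M,ML]$; its volume is denoted by $|Q|$. A \emph{patch} on $Q$ with density
$\varrho\in[1/M,M]$ is an $(M\log L)$-balanced measure
\[
\omega=\sum_{y\in Y}\delta_y-\varrho\,1_Q\,dS,
\]
where the points of $Y\subset Q$ have mutual distances at least $1/M$. In all applications $M$ is
bounded in terms of the data in Assumption~\ref{ass}, and we do not track it. The push-forward of
a patch under an affine map with bounded bi-Lipschitz constant is again a patch. By
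Lemma~\ref{lem:far} and \eqref{eq:near}, patches satisfy
\begin{equation}\label{eq:patch}
|I(H,\omega)-I(H\chi_\ell,\omega)|\lesssim\frac{L^n\log^2L}{\ell}\quad(1\le\ell\le L),
\qquad |I(H,\omega)|\lesssim L^n\log^2L .
\end{equation}
We abbreviate $\delta(L):=L^{-1/3}\log^2L$.

Let $z\in\Gamma$, let $T_z$ be the tangent plane at $z$, and let $\pi$ be the orthogonal
projection onto $T_z$. Let $Q\subset T_z$ be an ellipsoid of size $L\le R^{1/2}$ centered at $z$.
Denote by $P$ the piece of $\Gamma$ near $z$ that is a graph over $Q$, and define
\[
\omega_Q:=\sum_{x\in X\cap P}\delta_{\pi x}-\rho(z)1_Q\,dS .
\]
The graph has height $O(1)$, slope $O(L/R)=O(1/L)$ and second derivatives $O(L^{-2})$. Therefore
the push-forward of $\rho1_P\,dS$ under $\pi$ has density $\rho(z)+O(1/L)$, and
\[
|(H\chi_\ell)(x-y)-(H\chi_\ell)(\pi x-\pi y)|\lesssim L^{-1}|x-y|^{1-n}1_{\{|x-y|<4\ell\}}
\qquad(x,y\in P).
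\]
With \eqref{eq:near} we obtain, for every $Y\subset\Gamma$ with mutual distances $\gtrsim1$,
\begin{equation}\label{eq:flatten}
I(H\chi_\ell,\nu_Y|_P)=I\Big(H\chi_\ell,\sum_{y\in Y\cap P}\delta_{\pi y}-\rho(z)1_Q\,dS\Big)
+O(\ell L^{n-1}).
\end{equation}
For $1\le\ell\le L$, the $2\ell$-neighborhood of $\partial P$ in $\Gamma$ is covered by
$O(\ell L^{n-1})$ unit balls. So \eqref{eq:near} also gives
\begin{equation}\label{eq:cross}
\int_P\int_{\Gamma\setminus P}|H\chi_\ell|(x-y)\,d|\nu_Y|(y)\,d|\nu_Y|(x)\lesssim\ell^2L^{n-1}.
\end{equation}

\begin{lemma}\label{lem:patch}
The measure $\omega_Q$ is a patch. For $1\le\ell\le L$ and every kernel $H$,
\[
I(H,\omega_Q)=m_{H,\ell}(P)+O\big(\ell^{-1}L^n\log^2L+\ell^2L^{n-1}\big).
\]
\end{lemma}

\begin{proof}
We show that $\omega_Q$ is $C\log L$-balanced. Let $\phi$ be a bump of scale $t\ge1$. After
multiplying by a cut-off function we may assume $t\lesssim L$. A Whitney partition of unity gives
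$1_Q=\eta_0+\sum_{k\ge1}\eta_k$ on $T_z$. Here $0\le\eta_0\le1$ is supported within distance $C$
of $\partial Q$. Each $\eta_k$, $k\ge1$, is a bounded multiple of a bump of scale $t_k\ge1$,
supported in $Q$ at a distance comparable to $t_k$ from $\partial Q$.

Separation gives $|\omega_Q(\phi\eta_0)|\lesssim t^{n-1}$. For $k\ge1$ we apply
Lemma~\ref{lem:interior} to the function $(\phi\eta_k)\circ\pi$ on $P$. The change of the density
costs $O(\min\{t,t_k\}^n/L)$, and hence
$|\omega_Q(\phi\eta_k)|\lesssim\min\{t,t_k\}^{n-1}$. The support of $\phi$ meets $O(1)$ pieces
with $t_k>t$, and $O((t/2^j)^{n-1})$ pieces with $t_k\in[2^j,2^{j+1})$ if $2^j\le t$. Thus
$|\omega_Q(\phi)|\lesssim t^{n-1}\log L$. The formula now follows from \eqref{eq:patch},
\eqref{eq:flatten} and \eqref{eq:cross}.
\end{proof}

The next lemma is the key step. It turns the global minimality of $X$ into a local statement.

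\begin{lemma}\label{lem:surgery}
Every patch $\omega'$ on $Q$ with density $\rho(z)$ satisfies
\[
I(G,\omega_Q)\le I(G,\omega')+CL^n\delta(L).
\]
\end{lemma}

\begin{proof}
Let $\ell=L^{1/3}$. Delete the atoms of $\omega'$ that lie within distance $1$ of $\partial Q$.
This changes the value on a bump of scale $t$ by $O(t^{n-1})$, so the result is still a patch. By
\eqref{eq:near} and \eqref{eq:patch}, the energy changes by $O(L^n\delta(L))$. We may therefore
assume that there are no such atoms.

Lift the atoms of $\omega'$ to $P$ and add the points of $X\setminus P$. This gives a set
$Y\subset\Gamma$ with mutual distances $\gtrsim1$. The measure $\theta:=\nu_Y-\nu$ is the lift of
$\omega'-\omega_Q$ to $P$, so it is $C\log L$-balanced. In particular,
$|\#Y-N|=|\theta(1)|\lesssim L^{n-1}\log L$.

We split $G$ into $G\chi_\ell$ and $G(1-\chi_\ell)$. In the near field, the pairs with both points
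outside $P$ cancel. By \eqref{eq:cross}, \eqref{eq:flatten} and \eqref{eq:patch},
\[
I(G\chi_\ell,\nu_Y)-I(G\chi_\ell,\nu)=I(G,\omega')-I(G,\omega_Q)+O(L^n\delta(L)).
\]
The function $G(1-\chi_\ell)$ vanishes near the origin. By Lemmas~\ref{lem:interior}
and~\ref{lem:far}, the far field satisfies
\[
I(G(1-\chi_\ell),\nu_Y)-I(G(1-\chi_\ell),\nu)=2\theta(U^\ell)+I(G(1-\chi_\ell),\theta)
=O(L^n\delta(L)).
\]
The two left-hand sides add up to $\F(Y)-\F(X)$. By Lemma~\ref{lem:potential}\,(i), this
difference is at least $-CL^{n-1}\log L$.
\end{proof}

For $2\le\lambda\le R^{1/2}$, let $Q_{z,\lambda}\subset T_z$ be the ball centered at $z$ with
$\rho(z)|Q_{z,\lambda}|=\lambda^n$. It has size $\lambda$. We write $P_{z,\lambda}$ and
$\omega_{z,\lambda}$ for the corresponding piece of $\Gamma$ and the corresponding patch.
Averaging over $z$ recovers $m_{H,\ell}$ from these patches.

\begin{lemma}\label{lem:average}
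Let $4\le\lambda^2\le r\le R$ and $\ell=\lambda^{1/3}$. Assume that $u$ is either the indicator
function of a piece $P$ as above of size $r$, or a function on $\Gamma$ with $|u|\lesssim1$,
Lipschitz constant $O(1/r)$ and support of diameter $O(r)$. Then
\[
\int u\,dm_{H,\ell}=\lambda^{-n}\int_\Gamma u(z)\,I(H,\omega_{z,\lambda})\,\rho(z)\,dS_z
+O(r^n\delta(\lambda)).
\]
\end{lemma}

\begin{proof}
Let $a(z)$ be the radius of $Q_{z,\lambda}$. If $|x-z|\lesssim\lambda$, then $a(z)=a(x)+O(1)$,
because $\lambda^2\le R$. Hence the set of all $z$ with $x\in P_{z,\lambda}$ lies between the two
sets $\Gamma\cap B(x,a(x)\pm C)$. It follows that
\[
\lambda^{-n}\int_\Gamma1_{P_{z,\lambda}}(x)\rho(z)\,dS_z=1+O(1/\lambda).
\]
Put $u_\lambda(x):=\lambda^{-n}\int_\Gamma u(z)1_{P_{z,\lambda}}(x)\rho(z)\,dS_z$. The difference
$u-u_\lambda$ is bounded and has support of diameter $O(r)$. It is $O(1/\lambda)$, except, if
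$u=1_P$, on a neighborhood of $\partial P$ that is covered by $O(\lambda r^{n-1})$ unit balls.
Therefore
\[
\Big|\int(u-u_\lambda)\,dm_{H,\ell}\Big|\lesssim\ell\,(r^n/\lambda+\lambda r^{n-1})
\lesssim r^n\lambda^{-2/3}.
\]
By Fubini's theorem,
$\int u_\lambda\,dm_{H,\ell}=\lambda^{-n}\int u(z)\,m_{H,\ell}(P_{z,\lambda})\rho(z)\,dS_z$.
It remains to apply Lemma~\ref{lem:patch} with $L=\lambda$.
\end{proof}

For $1\le a,b\le n+1$ we introduce the kernels
$H_{ab}(x):=x_a\partial_bG(x)=(1-n)x_ax_b|x|^{-n-1}$. The matrix with entries $I(H_{ab},\omega)$
is the \emph{stress} of the patch $\omega$. Let $\Pi(z)$ be the matrix of the orthogonal
projection onto the tangent space at $z$. We now show that the local energy is determined by the
density and that the stress is isotropic.

\begin{proposition}\label{prop:local}
There is a constant $\xi_n$, depending only on $n$, such that for all $z\in\Gamma$, all
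ellipsoids $Q\subset T_z$ of size $L\le R^{1/2}$ centered at $z$, and all
$2\le\lambda\le R^{1/2}$,
\begin{align}
I(G,\omega_Q)&=\xi_n\,\rho(z)^{2-1/n}|Q|+O(L^{n-1/7}),\label{eq:energy}\\
I(H_{ab},\omega_{z,\lambda})&=-\Big(1-\frac1n\Big)\xi_n\,\rho(z)^{1-1/n}\lambda^n\,\Pi_{ab}(z)
+O(\lambda^{n-1/15}).\label{eq:stress}
\end{align}
\end{proposition}

\begin{proof}
\textbf{Step 1:} Comparison with a reference configuration.

Put $w(z,\lambda):=I(G,\omega_{z,\lambda})/(\rho(z)^{1-1/n}\lambda^n)$. For each $\lambda\ge2$ we
fix a set of Fekete points on the sphere $S^n$, with so many points that the preceding lemmas
apply to it with size $\lambda$, and we fix a base point. Let $\omega'$ be the resulting patch,
$\varrho'$ its density, and $w_0(\lambda)$ the resulting value of $w$. The function $w_0$ does not
depend on $\Gamma$, $\rho$ or $N$, and $|w_0(\lambda)|\lesssim\log^2\lambda$ by \eqref{eq:patch}.

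A similarity with ratio $(\varrho'/\rho(z))^{1/n}$ maps $\omega'$ to a patch on $Q_{z,\lambda}$
with density $\rho(z)$. It multiplies the energy by $(\rho(z)/\varrho')^{1-1/n}$.
Lemma~\ref{lem:surgery} thus gives $w(z,\lambda)\le w_0(\lambda)+C\delta(\lambda)$. Exchanging
the roles of the two configurations, we arrive at
\begin{equation}\label{eq:w}
|w(z,\lambda)-w_0(\lambda)|\lesssim\delta(\lambda).
\end{equation}

\textbf{Step 2:} Independence of size and shape.

We may assume $L\ge4$. Let $\lambda\ge2$ with $L^{1/4}\le\lambda\le L^{1/2}$. We apply
Lemma~\ref{lem:patch} with $\ell=\lambda^{1/3}$, then Lemma~\ref{lem:average} with $u=1_P$ and
$r=L$, and then \eqref{eq:w}. This gives
\begin{equation}\label{eq:shape}
I(G,\omega_Q)=w_0(\lambda)\int_P\rho^{2-1/n}\,dS+O(L^n\delta(\lambda))
=w_0(\lambda)\rho(z)^{2-1/n}|Q|+O(L^n\delta(\lambda)).
\end{equation}
For the reference patch of size $L$, \eqref{eq:shape} reads
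$|w_0(L)-w_0(\lambda)|\lesssim\delta(\lambda)$. If $L\le L'\le L^2$, the value $\lambda=L^{1/2}$
is admissible for both $L$ and $L'$. Hence
\[
|w_0(L')-w_0(L^{1/2})|\lesssim\delta(L^{1/2})\lesssim L^{-1/7}\qquad(L\le L'\le L^2).
\]
Summing along the sequence $L,L^2,L^4,\dots$ shows that $w_0$ has a limit $\xi_n$ at infinity and
that $|w_0(L^{1/2})-\xi_n|\lesssim L^{-1/7}$. Now \eqref{eq:energy} follows from \eqref{eq:shape}
with $\lambda=L^{1/2}$.

\textbf{Step 3:} Shearing.

Take $z$ as the origin. Let $B$ be a symmetric matrix with $B=\Pi(z)B\Pi(z)$,
$\operatorname{tr}B=0$ and $\|B\|\le1$. For $|\tau|\le1$ put $A_\tau:=e^{\tau B}$ and
\[
e(\tau):=I(G\circ A_\tau,\omega_{z,\lambda}).
\]
This is the energy of the push-forward of $\omega_{z,\lambda}$ under $A_\tau$. The push-forward is
a patch with density $\rho(z)$ on the ellipsoid $A_\tau Q_{z,\lambda}$, which has the same volume
as $Q_{z,\lambda}$. Lemma~\ref{lem:surgery} for this ellipsoid, and \eqref{eq:energy} for both
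ellipsoids, yield
\[
e(\tau)\ge e(0)-C\lambda^{n-1/7}.
\]
The functions $\partial_\tau^2(G\circ A_\tau)$ are kernels with uniform bounds, so
$|e''(\tau)|\lesssim\lambda^n\log^2\lambda$ by \eqref{eq:patch}. Taylor's formula at
$\tau=\pm\lambda^{-1/14}$ gives
$|e'(0)|\lesssim\lambda^{n-1/14}\log^2\lambda\lesssim\lambda^{n-1/15}$.

Let $S$ be the stress of $\omega_{z,\lambda}$. It is symmetric, $S=\Pi(z)S\Pi(z)$, and
$e'(0)=\operatorname{tr}(BS)$. As $B$ was arbitrary,
$S=\frac1n(\operatorname{tr}S)\Pi(z)+O(\lambda^{n-1/15})$. Finally,
$\operatorname{tr}S=(1-n)I(G,\omega_{z,\lambda})$, and \eqref{eq:energy} gives
\eqref{eq:stress}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:energy}]
Let $\lambda=R^{1/2}$ and $\ell=\lambda^{1/3}$. Lemmas~\ref{lem:interior} and~\ref{lem:far} give
$\F(X)=m_{G,\ell}(\Gamma)+O(R^n/\ell)$. By Lemma~\ref{lem:average} with $u=1$ and $r=R$, and by
\eqref{eq:energy},
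\[
\F(X)=\xi_n\int_\Gamma\rho^{2-1/n}\,dS+O(R^{n-1/14}).
\]
Undoing the dilation proves the theorem. On $S^n$, the minimum of $\sum_{i\ne j}G(x_i-x_j)$ is at
most $N^2-cN^{2-1/n}$ with some $c>0$, see \cite{KS}. Hence $\xi_n<0$.
\end{proof}

\subsection{The local error (proof of Theorem~\ref{th:local})}
Stationarity relates the potential to the stress, through the commutator of $V$ with a tangential
derivative. We continue to use the dilated variables.

\begin{lemma}\label{lem:stationary}
Let $1\le r\le R$. Let $\psi$ be a vector field on $\R^{n+1}$ that is tangential on $\Gamma$ and
such that the components of $\psi/r$ are bumps of scale $r$ supported in a common ball of radius
$r$. Then
\[
\Big|\int_\Gamma\big(U+\beta\rho^{1-1/n}\big)\divG(\rho\psi)\,dS\Big|\lesssim r^{n-1/30}.
\]
\end{lemma}

\begin{proof}
For $r<4$ this follows from Lemma~\ref{lem:potential}\,(ii). Let $r\ge4$, and put
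$\lambda:=r^{1/2}$, $\ell:=\lambda^{1/3}$ and $q:=\divG(\rho\psi)$.

\textbf{Step 1:} The commutator.

The function
\[
k(x,y):=(\psi(x)-\psi(y))\cdot\nabla G(x-y)
\]
is symmetric and of size $O(|x-y|^{1-n})$. Since $\F$ is stationary at $X$ under the flow of
$\psi$,
\[
\sum_{x,y\in X,\ x\ne y}k(x,y)=2\sum_{x\in X}\psi(x)\cdot\nabla_\Gamma V\rho(x).
\]
Integration by parts on $\Gamma$, after regularizing $G$ at the origin, gives
\[
\int_\Gamma k(x,y)\rho(y)\,dS_y=\psi(x)\cdot\nabla_\Gamma V\rho(x)-Vq(x),\qquad
\iint k(x,y)\rho(x)\rho(y)\,dS_x\,dS_y=-2\int_\Gamma q\,V\rho\,dS .
\]
Combining the three identities, we obtain
\begin{equation}\label{eq:commutator}
\iint_{x\ne y}k\,d\nu\,d\nu=2\int_\Gamma Uq\,dS .
\end{equation}

\textbf{Step 2:} The far field.

For $t=\ell,2\ell,4\ell,\dots$ let $k_t(x,y):=k(x,y)(\chi_{2t}-\chi_t)(x-y)$. If $t\le r$, then
$|\nabla_x^i\nabla_y^jk_t|\lesssim t^{1-n-i-j}$ for $i,j\le2$. Since $\nu$ is balanced, the
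function $u_t(x):=\int k_t(x,y)\,d\nu(y)$ satisfies $|\nabla^iu_t|\lesssim t^{-i}$ for $i\le2$.
Its support has diameter $O(r)$, so a partition of unity at scale $t$ gives
$|\nu(u_t)|\lesssim r^n/t$.

If $t>r$, we use the symmetry of $k_t$ to write $\iint k_t\,d\nu\,d\nu=2\nu(\psi\cdot v_t)$ with
$v_t:=\big((\chi_{2t}-\chi_t)\nabla G\big)*\nu$. Here $|\nabla^iv_t|\lesssim t^{-1-i}$ for
$i\le2$. Hence $(t/r)\,\psi\cdot v_t$ is a bounded multiple of a bump of scale $r$, and we get
the bound $r^n/t$ again. In total, the far field contributes $O(r^n/\ell)$ to the left-hand side
of \eqref{eq:commutator}.

\textbf{Step 3:} The near field.

By Taylor's formula,
$k(x,y)=\sum_{a,b}\partial_a\psi_b(x)H_{ab}(x-y)+O(r^{-1}|x-y|^{2-n})$. We estimate the remainder
by \eqref{eq:near} with $j=2$. Then we apply Lemma~\ref{lem:average} with $u=\partial_a\psi_b$,
and \eqref{eq:stress}. With $p:=1-1/n$ and $\sum_{a,b}\Pi_{ab}\partial_a\psi_b=\divG\psi$, this
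gives
\begin{align*}
\iint_{x\ne y}k(x,y)\chi_\ell(x-y)\,d\nu\,d\nu
&=\sum_{a,b}\int\partial_a\psi_b\,dm_{H_{ab},\ell}+O(\ell^2r^{n-1})\\
&=-p\,\xi_n\int_\Gamma\rho^{1+p}\divG\psi\,dS+O(r^n\lambda^{-1/15}).
\end{align*}
Integration by parts shows that $p\int\rho^{1+p}\divG\psi\,dS=(1+p)\int\rho^pq\,dS$. Since
$2\beta=(1+p)\xi_n$ and $\lambda=r^{1/2}$, the claim follows from \eqref{eq:commutator}.
\end{proof}

From now on we use the original variables. We set
\[
\varepsilon:=1/30,\qquad\sigma:=\mu_N-(\rho+h\rho_1)\,dS,\qquad Z:=h^{-1}V\sigma\quad\text{on }\Gamma .
\]

\begin{proof}[Proof of Theorem~\ref{th:local}]
By \eqref{eq:rho1} we have $Z(x)=U(x/h)+\beta\rho(x)^{1-1/n}-\kappa$. After rescaling,
Lemma~\ref{lem:stationary} states that
\begin{equation}\label{eq:Zdiv}
\Big|\int_\Gamma Z\divG(\rho\psi)\,dS\Big|\lesssim r^n(h/r)^\varepsilon
\end{equation}
if $h\le r\le1$, $\psi$ is tangential, and the components of $\psi/r$ are bumps of scale $r$ with
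a common ball. We first show that
\begin{equation}\label{eq:Z}
\Big|\int_\Gamma Z\varphi\,dS\Big|\lesssim r^n(h/r)^\varepsilon
\qquad\text{for all bumps $\varphi$ of scale $r$, $h\le r\lesssim1$.}
\end{equation}

\textbf{Step 1:} Bumps with mean zero.

Let $r\le r_0$, where $r_0$ is a small constant, and let $\int_\Gamma\varphi\,dS=0$. Near the
support of $\varphi$ we parametrize $\Gamma$ as a graph $\Phi$ over a tangent plane, with area
element $J$. The function $(\varphi\circ\Phi)J$ has mean zero and is supported in a cube of side
$O(r)$. Integrating in one variable after another, we write it as $\operatorname{div}v$, where $v$
is supported in a cube of side $O(r)$ and $|\nabla^jv|\lesssim r^{1-j}$ for $j\le2$. The
tangential field $\psi=(\rho J)^{-1}\sum_iv_i\partial_i\Phi$ satisfies $\divG(\rho\psi)=\varphi$.
So \eqref{eq:Z} follows from \eqref{eq:Zdiv} in this case.

\textbf{Step 2:} General bumps.

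For $z\in\Gamma$, let $b_{z,t}$ be the multiple of $\chi_t(\cdot-z)$ with integral one over
$\Gamma$, and put $\bar Z(z,t):=\int_\Gamma Zb_{z,t}\,dS$. Let $r_1:=r_0/8$. By Step 1,
\[
|\bar Z(z,t)-\bar Z(z',t')|\lesssim(h/t)^\varepsilon
\qquad\text{if }h\le t\le r_1,\quad t\le t'\le2t,\quad|z-z'|\le t .
\]
Since $\Gamma$ is compact and connected, there is a number $c_0$ with
$|\bar Z(z,r_1)-c_0|\lesssim h^\varepsilon$ for all $z$. Summing over dyadic scales, we get
$|\bar Z(z,t)-c_0|\lesssim(h/t)^\varepsilon$ for $h\le t\le r_1$.

A bump of scale $r\le r_1$ is, on $\Gamma$, the sum of $O(r^n)\,b_{z,r}$ and a bounded multiple of
a bump with mean zero of scale $3r$. This proves \eqref{eq:Z} with $Z-c_0$ in place of $Z$ for
$r\le r_1$, and a partition of unity extends it to $r\lesssim1$. The measure $\sigma$ has total
mass zero, so $\int Z\,d\mu_0=0$. Testing $Z-c_0$ with the smooth density of $\mu_0$ therefore
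gives $|c_0|\lesssim h^\varepsilon$. This proves \eqref{eq:Z}.

\textbf{Step 3:} Duality.

Let $\phi$ be a bump of order $4$ and scale $r$, supported in $B(z,r)$, and let $v$ solve
$Vv=\phi$ on $\Gamma$. Then
\begin{equation}\label{eq:dual}
|\nabla_\Gamma^jv(x)|\lesssim r^n(r+|x-z|)^{-n-1-j},\qquad j\le2 .
\end{equation}
Indeed, $\nabla_\Gamma^jV^{-1}$ is a pseudodifferential operator of order $j+1\le3$. It maps the
Besov space $B^{j+1}_{\infty,1}(\Gamma)$ to $L^\infty(\Gamma)$, and interpolation between $C^0$
and $C^4$ bounds the norm of $\phi$ in that space by $Cr^{-1-j}$. This gives \eqref{eq:dual} for
$|x-z|\le2r$. For $|x-z|>2r$, \eqref{eq:dual} follows from the bound $C|x-y|^{-n-1-j}$ for the
Schwartz kernel of the operator off the diagonal.

By \eqref{eq:dual}, a dyadic partition of unity about $z$ writes $v$ as a finite sum
$\sum_{k\ge0}r^{-1}2^{-k(n+1)}\varphi_k$, where $\varphi_k$ is a bounded multiple of a bump of
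scale comparable to $2^kr\lesssim1$. With \eqref{eq:Z} we conclude that
\[
|\sigma(\phi)|=h\Big|\int_\Gamma Zv\,dS\Big|
\lesssim h\sum_{k\ge0}r^{-1}2^{-k(n+1)}(2^kr)^n(h/r)^\varepsilon
\lesssim h\,r^{n-1}(h/r)^\varepsilon .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:korevaar}]
Let $r_0$ be so small that $\Gamma\cap B(x,t)$ is connected for all $x\in\Gamma$ and $t\le r_0$.
Let $t$ run through $h,2h,4h,\dots,t_*$, where $t_*$ is the last of these numbers not exceeding
$\min\{r,r_0,1\}$. For each $t$ choose a partition of unity $\{\eta_{t,k}\}_k$ on $\Gamma$ that
consists of bounded multiples of bumps of order $4$, supported in balls $B(z_{t,k},t)$ with
bounded overlap and centers $z_{t,k}\in\Gamma$. Put
\[
\Theta_t:=\sum_k1_E(z_{t,k})\,\eta_{t,k}.
\]
Then $\Theta_t=1_E$ at all points of $\Gamma$ whose distance from $\partial E$ exceeds $t$.

The function $1_E-\Theta_h$ is supported in $O(K(r/h)^{n-1})$ balls of radius $h$. By
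Lemma~\ref{lem:potential}\,(ii), each of them has $|\sigma|$-measure $O(h^n)$. Hence
$|\sigma(1_E-\Theta_h)|\lesssim Khr^{n-1}$. For $t<t_*$, the difference
$\Theta_t-\Theta_{2t}=\sum_k\eta_{t,k}(\Theta_t-\Theta_{2t})$ has only $O(K(r/t)^{n-1})$ terms
that do not vanish on $\Gamma$. Theorem~\ref{th:local} gives
\[
|\sigma(\Theta_t-\Theta_{2t})|\lesssim Khr^{n-1}(h/t)^\varepsilon .
\]
Finally, $\Theta_{t_*}$ has $O(1)$ terms, so $|\sigma(\Theta_{t_*})|\lesssim hr^{n-1}$. Summation
over $t$ yields $|\sigma(E)|\lesssim(1+K)hr^{n-1}$. Since $h\int_E|\rho_1|\,dS\lesssim hr^n$, the
same bound holds for $\mu_N(E)-\mu(E)$. Multiplication by $N=h^{-n}$ finishes the proof.
\end{proof}

\section{Examples}\label{sec:examples}
We specialize the results to classical Fekete points on two surfaces.

\subsection{Example 1: the sphere}
On $S^n$ the equilibrium density is constant, $f=1$, and $\rho_1=0$. All spherical caps satisfy
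the hypothesis of Corollary~\ref{cor:korevaar} with $r=2$ and a common $K$. Therefore
\[
\sup_{E\text{ cap}}\Big|\frac{\#(X\cap E)}N-\frac{|E|}{|S^n|}\Big|\le CN^{-1/n}.
\]
For Thomson's problem the bound is $CN^{-1/2}$. We do not claim that this order is optimal for
caps on the sphere. For a fixed smooth test function, Theorem~\ref{th:local} gives the smaller
error $O(N^{-31/(30n)})$. In particular, the electric field of $\mu_N$ is of this order on compact
subsets of the open unit ball. Theorem~\ref{th:energy} becomes
\[
\sum_{i\ne j}|x_i-x_j|^{1-n}=N^2+\xi_n|S^n|^{1/n-1}N^{2-1/n}+O\big(N^{2-15/(14n)}\big).
\]

\subsection{Example 2: ellipsoids}
On the ellipsoid $\sum_ix_i^2/a_i^2=1$, the equilibrium density is proportional to
$(\sum_ix_i^2/a_i^4)^{-1/2}$. It is not constant unless all $a_i$ are equal. Whenever $\rho$ is
not constant, \eqref{eq:rho1} and $\xi_n<0$ imply $\rho_1\ne0$. Choose $z\in\Gamma$ and a small
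$r>0$ such that $\rho_1$ has no zero in $\Gamma\cap B(z,2r)$. Theorem~\ref{th:local} for the fixed
function $\phi=\chi_r(\cdot-z)$ gives
\[
N^{1/n}(\mu_N-\mu)(\phi)\longrightarrow\int_\Gamma\phi\rho_1\,dS\ne0 .
\]
The function $\phi$ is an average of the indicator functions of the balls $B(z,t)$ with
$r\le t\le2r$. Thus, for every large $N$, one of the sets $\Gamma\cap B(z,t)$ has discrepancy at
least $cN^{-1/n}$. So the rate in \eqref{eq:korevaar} is exact on every surface whose equilibrium
density is not constant.

\end{document}
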